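\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{palatino}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Fb}{\overline{\bbF}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\nr}{nr}
\newcommand{\thmbox}[1]{\par\medskip\noindent\fbox{\parbox{0.97\linewidth}{#1}}\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1.}}

\title{\textbf{Regular graphs whose girth exceeds\\ their diameter by a constant factor}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

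\begin{abstract}
\noindent
We construct regular graphs of degree at least three and arbitrarily large diameter~$k$ whose girth is at least $\frac{160}{159}k-9$. Linial and Simkin asked whether the girth of a graph of minimum degree at least three can exceed its diameter by an unbounded amount. Our graphs show that it can do so by a constant factor, even among regular graphs. Two constructions are involved. One is an arithmetic graph of large girth, in which we determine where the distant pairs of vertices lie when the underlying field is large. The other rewires a cyclic cover of this graph so as to bring those pairs together without creating short cycles.
\end{abstract}

\section{Introduction}

The \emph{Moore bound} $1+d+d(d-1)+\dots+d(d-1)^{k-1}$ is an upper bound for the order of a $d$-regular graph of diameter~$k$, and a lower bound for the order of one of girth $2k+1$. The search for graphs that come near it has therefore split into two problems, one about diameter and one about girth; see Miller \& \v{S}ir\'a\v{n}~\cite{MS}.

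Constructions for the diameter problem make free use of short cycles. Bevan's butterfly Cayley graphs~\cite{Bevan} contain large complete bipartite graphs. The graphs of Cames van Batenburg \& Korsky~\cite{CK}, which attain the Moore bound asymptotically for each fixed diameter, contain large cliques. In this paper we ask for small diameter and large girth in the same graph.

The girth $g$ and diameter $k$ of a graph containing a cycle satisfy $g\leqslant2k+1$. Moore graphs have $g=2k+1$ and generalised polygons have $g=2k$, but when all degrees are at least three, both exist only for bounded~$k$~\cite{BI,Damerell,FH}. For unbounded $k$, the argument of Erd\H{o}s \& Sachs~\cite{ES} gives regular graphs with $g\geqslant k$. Linial \& Simkin~\cite{LS} raise the problem of improving on this, and ask whether $g-k$ is even unbounded among graphs of minimum degree at least three.

For regular graphs there is a particular difficulty. If $g\geqslant(1+\varepsilon)k$, then the Moore bound forces the girth to be at least $(1+\varepsilon-o(1))\log_{d-1}$ of the order, which is beyond the known probabilistic constructions. Arithmetic graphs, such as those of Lubotzky, Phillips \& Sarnak~\cite{LPS} and Morgenstern~\cite{Morgenstern}, do have such girth. However, the congruences that make their cycles long also force certain pairs of vertices far apart~\cite{Sardari,SZ,KV}. We overcome this as follows.

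\thmbox{
\begin{thm}\label{thmMain}
For any $m\geqslant40$ and every odd prime power $q$ that is sufficiently large in terms of~$m$, there is a $(q+1)$-regular graph with girth at least $160m-4$ and diameter at most $159m+4$.
\end{thm}
}

The degree of these graphs grows with their girth. We do not settle the question for a fixed degree, and we have not tried to optimise the constant.

Both of our constructions rest on a ring of skew polynomials. Let $q$ be an odd prime power and write $\bar a=a^q$ for $a\in\bbF_{q^2}$. Let $\cO$ be the ring of polynomials in $s$ over $\bbF_{q^2}$, with $sa=\bar as$. Put $t=s^2$, so that $R=\bbF_q[t]$ is central. Each $\gamma\in\cO$ is uniquely $\alpha+\beta s$ with $\alpha,\beta\in\bbF_{q^2}[t]$, and we set
$$
\bar\gamma=\bar\alpha-\beta s,\qquad
\nr\gamma=\gamma\bar\gamma=\alpha\bar\alpha-t\beta\bar\beta,\qquad
\langle\gamma,\delta\rangle=\nr(\gamma+\delta)-\nr\gamma-\nr\delta .
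$$
Conjugation reverses products, and the norm is multiplicative. By $\deg\gamma$ we always mean the degree in~$s$. This equals the degree of $\nr\gamma$ in~$t$, so only $0$ has norm~$0$.

Let $\tau=1-t$ and $U=\{\zeta\in\bbF_{q^2}:\zeta\bar\zeta=1\}$. The $q+1$ elements $1+bs$ with $b\in U$ are called \emph{letters}. They have norm~$\tau$. A product of letters is a \emph{reduced word} if no letter is next to its conjugate.

A letter $\ell=1+bs$ divides $\gamma$ on the left exactly when $\tau\mid\bar\ell\gamma$. Suppose that $\tau\mid\nr\gamma$ but $\tau\nmid\gamma$. Modulo $\tau$ we have $\gamma\equiv\alpha+\beta s$ for constants with $\alpha\bar\alpha=\beta\bar\beta\neq0$, and $\bar\ell\gamma\equiv(\alpha-b\bar\beta)+(\beta-b\bar\alpha)s$. So exactly one letter, given by $b=\beta/\bar\alpha$, divides $\gamma$ on the left. By conjugation, exactly one divides it on the right. It follows by induction that no reduced word is divisible by~$\tau$, and that an element of norm $\tau^k$ not divisible by $\tau$ has the form $w\zeta$, with $w$ a reduced word of length $k$ and $\zeta\in U$.

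\section{The first construction}

Fix integers $n$ and $r$ with $5\leqslant r\leqslant n/40$, and put $h=3r+6$. Implied constants depend only on~$n$. Let $f\in R$ be monic and irreducible of degree $n$ in~$t$, with $\tau$ a nonsquare modulo~$f$. For example, take the minimal polynomial of $1-\omega$, where $\omega$ generates $\bbF_{q^n}^\times$. Let
$$
\Gamma=(\cO/f\cO)^\times/(R/fR)^\times\;\cong\;\mathrm{PGL}_2(q^n).
$$
The graph $X$ has as vertices the cosets $xU$, $x\in\Gamma$, and $xU$ is joined to $x\ell U$ for each letter~$\ell$. This is well defined because conjugation by $U$ permutes the letters. So $X$ is a quotient of a Cayley graph of Morgenstern's type. It is vertex-transitive and has at most $q^{3n}$ vertices. We write $d(\cdot,\cdot)$ for distance in~$X$.

Let $\cM$ be the set of $M\in\cO$ with $\deg M\leqslant h$ and $\tau\nmid\nr M$. We call $xU$ and $xMU$ \emph{partners} if $M\in\cM$. This relation is reflexive, symmetric and invariant under~$\Gamma$.

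In the following theorem, the girth argument is that of~\cite{LPS,Morgenstern}, and (c) is the familiar metacommutation of quaternions~\cite{CS}.

\thmbox{
\begin{thm}\label{thmX}
The graph $X$ has the following properties.
\begin{enumerate}[\upshape(a)]\itemsep0pt
\item It is $(q+1)$-regular, with girth at least $4n$.
\item A vertex has at most $q^{2h+2}$ partners, any two of which are at least $2n-2h$ apart.
\item If $y,y'$ are partners, then each neighbour of $y$ has exactly one partner adjacent to~$y'$.
\item If $y,y'$ are distinct partners, then $O(q^{3n/2+h+4})$ vertices $z$ satisfy $d(y,z)+d(z,y')\leqslant4n$.
\end{enumerate}
\end{thm}
}

\begin{proof}
(a) Let $w$ be a reduced word of length $L\geqslant1$ with $xwU=xU$. Then $w\zeta\equiv\lambda\pmod f$ for some $\zeta\in U$ and $\lambda\in R$. As $\lambda^2\equiv\tau^L$, the length $L$ is even, and $\gamma=\pm w\zeta$ is congruent to $\tau^{L/2}$ for one choice of sign. Now
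$$
\nr(\gamma-\tau^{L/2})=\tau^{L/2}\big(2\tau^{L/2}-\gamma-\bar\gamma\big)
$$
is nonzero and divisible by $f^2$. The last factor has degree at most $L/2$ in~$t$, so $L\geqslant4n$. Hence $X$ is $(q+1)$-regular, its non-backtracking walks correspond to reduced words, and its girth is at least~$4n$.

(b) The first claim holds because $|\cM|\leqslant q^{2h+2}$. Suppose $xM_1wU=xM_2U$, where $w$ is reduced of length $L$ and $1\leqslant L<2n-2h$. For some $\zeta\in U$, the element $\delta=\zeta\bar M_2M_1w$ is congruent modulo $f$ to an element of~$R$. Since $\deg\delta<2n$, it lies in~$R$. Then $\tau$ divides $\nr\delta=\delta^2$, and hence divides~$\delta$. But $\bar M_2M_1$ is invertible modulo~$\tau$, so $\tau\mid w$, a contradiction.

(c) Let $y=xU$ and $y'=xMU$, and let $\ell$ be a letter. The norm of $\bar\ell M$ is divisible by $\tau$ exactly once, so $\bar\ell M=M'\ell'$ with $M'\in\cM$ and $\ell'$ a letter. Then $x\ell M'U$ is a partner of $x\ell U$ adjacent to~$y'$. It is unique by~(b).

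(d) Let $y=xU$ and $y'=xMU$. We first count non-backtracking walks of length $L\leqslant4n$ from $y$ to~$y'$. Such a walk is determined by an element $\delta=w\zeta\bar M=\alpha+\beta s$, of norm $\tau^L\nr M$, that is congruent modulo $f$ to some $\lambda\in R$. We may take $\lambda^2\equiv\nr\delta\pmod{f^2}$, which leaves two possibilities for $\lambda$ modulo~$f^2$.

Since $f^2\mid\nr(\delta-\lambda)$, we have $\alpha+\bar\alpha\equiv2\lambda\pmod{f^2}$. Also $\alpha-\bar\alpha\equiv0\pmod f$, and $\alpha$ has degree at most $2n+h/2$ in~$t$. So there are $O(q^{n+h+2})$ choices for~$\alpha$. Each determines $\beta\bar\beta$, and unique factorisation in $\bbF_{q^2}[t]$ then leaves $O(q^2)$ choices for~$\beta$. Thus there are $O(q^{n+h+4})$ walks. There are also only $O(1+q^{L-2n+1})$, because by (a) the last $2n-1$ steps are determined by the others.

Each $z$ under consideration is within distance $(4n-L)/2$ of such a walk, for some $L$, and $L\geqslant2n-2h$ by~(b). Use the first bound for $L\geqslant3n$ and the second for $L<3n$.
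\end{proof}

By (b) and (c), if $y$ and $y'$ are partners, then each non-backtracking walk from $y$ has a unique \emph{parallel} non-backtracking walk from~$y'$, with corresponding vertices being partners. If $y\neq y'$, then corresponding vertices are distinct.

Next we show that partners account for all the distant pairs in~$X$. We use the estimates of Lang \& Weil~\cite{LW}. For affine varieties of bounded degree in a space of bounded dimension, one of dimension $D$ has $O(q^D)$ points over~$\bbF_q$. If it is also absolutely irreducible and defined over~$\bbF_q$, then it has $(1+O(q^{-1/2}))q^D$ points.

\thmbox{
\begin{thm}\label{thmPaths}
Let $q$ be sufficiently large in terms of $n$. If $y$ is at distance more than $h$ from every partner of $y'$, then $y$ and $y'$ are joined by $\Omega(q)$ edge-disjoint paths, all of length $4n-r+3$ or all of length $4n-r+4$.
\end{thm}
}

The paths correspond to points of a variety over~$\bbF_q$. We find a component defined over $\bbF_q$ by examining the variety at infinity, where its equations become bilinear.

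\begin{proof}
Write $y=xU$ and $y'=x\xi U$ with $\xi\in\cO$. Choose $k\in\{4n-r+3,\,4n-r+4\}$ so that $\tau^{-k}\nr\xi$ is a square modulo~$f$. After multiplying $\xi$ by an element of~$R$, we may assume that $\nr\xi\equiv\tau^k\pmod{f^2}$. Put $e=k-2n$, and note that $e-3\geqslant2n-r$.

\step{The variety}
Let $\Fb$ be the algebraic closure of~$\bbF_q$. The map
$$
\alpha+\beta s\;\longmapsto\;\begin{pmatrix}\alpha&s\beta\\ s\bar\beta&\bar\alpha\end{pmatrix}
$$
identifies $\cO'=\cO\otimes_{\bbF_q}\Fb$ with the ring of $2\times2$ matrices over the commutative ring $\Fb[s]$ whose diagonal entries are even and whose other entries are odd. The norm becomes the determinant and the conjugate becomes the adjugate. The Frobenius map $\varphi$, whose fixed set is~$\cO$, raises coefficients to the $q$th power and interchanges both the rows and the columns.

Consider the vector spaces
\begin{align*}
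\Lambda'&=\{(\gamma,z)\in\cO'\times\Fb\;:\;\deg\gamma\leqslant k,\;\;\gamma\equiv z\xi\!\!\pmod f\},\\
\Lambda&=\{(\gamma,z)\in\Lambda'\;:\;\langle\gamma,\xi\rangle\equiv2z\tau^k\!\!\pmod{f^2}\}.
\end{align*}
Thus $\Lambda$ is the kernel of the linear map $\psi\colon\Lambda'\to\Fb[t]/(f)$ given by $(\langle\gamma,\xi\rangle-2z\tau^k)/f$. Expanding $\nr(\gamma-z\xi)$ shows that on $\Lambda$ we can write
$$
\nr\gamma-z^2\tau^k\;=\;f^2\,(\Phi_0+\Phi_1t+\dots+\Phi_et^e),
$$
where the $\Phi_j$ are quadratic forms. Let $Z\subseteq\Lambda$ be the cone on which they all vanish. It is stable under~$\varphi$.

Let $V_+$ and $V_-$ be the $\Fb[t]$-modules of column vectors over $\Fb[s]$ with parities (even, odd) and (odd, even) respectively. The degree of a vector is the largest degree of an entry. Each of $V_\pm$ has an $\Fb$-basis with one vector of each degree. If $u$ and $v$ lie in the same one of these modules, then $uv\tp\in\cO'$ has norm~$0$, and $\langle uv\tp,\xi\rangle=v\tp\bar\xi u$. For $u\in V_\pm$, put
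$$
L(u)=\{v\in V_\pm\;:\;v\tp\bar\xi u\equiv0\!\!\pmod f\}.
$$
Then $(fuv\tp,0)\in Z$ whenever $v\in L(u)$ and $\deg u+\deg v\leqslant e$.

\step{Using the hypothesis}
For nonzero $\theta\in\Fb$, let $u_\theta=(1,\theta s)\tp\in V_+$. We claim that for some~$\theta$, the module $L(su_\theta)\subseteq V_-$ has no nonzero vector of degree at most~$r$.

Otherwise, take three different vectors $u_1,u_2,u_3$ of this form, and nonzero $v_i\in L(su_i)$ of degree at most~$r$. Put $A_i=su_iv_i\tp$. Suppose the $A_i$ are linearly dependent over $\Fb(s)$. Since any two of the $u_i$ are independent, the $v_i$ are then polynomial multiples $p_iv$ of a single vector $v$ with coprime entries. At each of the $2n$ distinct roots of $f(s^2)$, the row $v\tp\bar\xi$ is nonzero, so it cannot annihilate both $su_1$ and~$su_2$. Hence $p_1p_2$ has $2n$ roots, which is impossible as $r<n$.

So the $A_i$ are independent. Viewing them as vectors of length four, their $3\times3$ minors give a nonzero $M\in\cO'$, of degree at most $3(r+2)=h$, that is orthogonal to all three. At a root of $f(s^2)$, either $M$ vanishes, or the $A_i$ remain independent and their orthogonal complement is spanned by~$\xi$. Thus $M\equiv\lambda\xi\pmod f$ for some $\lambda\in\Fb[t]$.

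The elements of degree at most $h$ satisfying such a congruence form a vector space stable under~$\varphi$. So we may take $M$ to be a nonzero element of~$\cO$, and then $y'=xMU$. Removing factors $\tau$ and letters from the left of $M$ gives $y'=xwM'U$, with $M'\in\cM$ and $w$ of length at most~$h$. This contradicts the hypothesis, and the claim follows.

\step{A point at infinity}
Fix $u=u_\theta$ as in the claim, and put $L=L(su)$. The map $V_-\to\Fb[t]/(f)$ given by $v\mapsto v\tp\bar\xi su$ is onto, because $\bar\xi su$ is nonzero at each root of $f(s^2)$. So $L$ has codimension~$n$.

Take a vector of least even degree in $L$ and one of least odd degree. These generate~$L$, and counting the degrees missing from $L$ shows that their degrees sum to $2n+1$. Both degrees exceed~$r$, so both are at most $2n-r\leqslant e-3$. In particular,
\begin{equation}\label{eqOnto}
v\mapsto v\tp\bar\xi su\ \text{ maps the vectors of degree at most $e-3$ in $V_-$ onto }\Fb[t]/(f).
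\end{equation}

Let $L_0$ be the space of vectors in $L$ of degree at most $e-3$. Evaluation of $L$ at a value of $s$ has rank~$2$, except at the roots of $sf(s^2)$, where it has rank~$1$. Since $L_0$ generates~$L$, the same is true of~$L_0$. So the members of $L_0$ that vanish somewhere lie in a proper subvariety, and we may fix $v\in L_0$ with coprime entries and degree exactly $e-3$. Let
$$
P=(f\,suv\tp,\,0)\;\in\;Z .
$$

\step{Only one component of $Z$ contains $P$}
The coefficient of $s^j$ in $\gamma\in\cO'$ has two entries that can be nonzero; call them $a_j$ and~$a_j'$. The equations $\Phi_0=0$ and $\Phi_e=0$ say that
\begin{equation}\label{eqCone}
a_0a_0'=z^2,\qquad a_ka_k'=z^2 .
\end{equation}
The five linear forms $a_0,a_0',a_k,a_k',z$ vanish at~$P$. They are independent on~$\Lambda'$, and their common kernel $W$ consists of the points $(fsB,0)$, where $B$ has degree at most $e-2$, odd diagonal entries and even off-diagonal entries. On $W\cap\Lambda$, the differential of $\sum\Phi_jt^j$ at $P$ is
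$$
B\;\longmapsto\;\langle suv\tp,sB\rangle\;=\;t\,v\tp\bar Bu .
$$

Consider this map on all of~$W$. As $B$ varies, $\bar Bu$ runs over all vectors of degree at most $e-1$ in~$V_-$, a space of dimension~$e$. Since $v=(v_1,v_2)\tp$ has coprime entries and degree $e-3$, those annihilated by $v\tp$ are the constant multiples of $s(v_2,-v_1)\tp$. So the map has rank $e-1$, and its image is the span of $t,\dots,t^{e-1}$. Its kernel contains every $B=u\tilde v\tp$ with $\tilde v\in V_-$ of degree at most $e-3$, and by~\eqref{eqOnto}, $\psi$ is onto when restricted to these.

It follows that the five linear forms remain independent on~$\Lambda$, and that the differentials of $\Phi_1,\dots,\Phi_{e-1}$ are independent on $W\cap\Lambda$. Together, these functions are therefore part of a system of local coordinates on $\Lambda$ at~$P$. So the completed local ring of $Z$ at $P$ is a power series ring modulo the two equations~\eqref{eqCone}.

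In five variables, \eqref{eqCone} defines a complete intersection of dimension~$3$. Its part with $z\neq0$ is smooth and irreducible, and its part with $z=0$ has dimension~$2$. So its coordinate ring is a graded domain, and the completed local ring is also a domain, in which $z\neq0$. Hence exactly one irreducible component $Z_0$ of $Z$ contains~$P$, and $z$ does not vanish identically on~$Z_0$.

\step{This component is defined over $\bbF_q$}
For each sign, let $E_\pm$ be the set of pairs $(\tilde u,\tilde v)\in V_\pm\times V_\pm$ such that
\begin{itemize}\itemsep0pt
\item $\deg\tilde u\leqslant2$, $\deg\tilde v\leqslant e-2$ and $\tilde v\in L(\tilde u)$, and
\item the map $w\mapsto w\tp\bar\xi\tilde u$ takes the vectors of degree at most $e-2$ in $V_\pm$ onto $\Fb[t]/(f)$.
\end{itemize}
This is a vector bundle over an open subset of an affine space. By~\eqref{eqOnto}, we have $(u,sv)\in E_+$ and $(su,v)\in E_-$. Thus the sets
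$$
C_\pm=\{(f\tilde u\tilde v\tp,0):(\tilde u,\tilde v)\in E_\pm\}
$$
are irreducible subsets of~$Z$, and both contain~$P$. So both lie in~$Z_0$. Now $\varphi$ interchanges $C_+$ and~$C_-$. Hence $\varphi(Z_0)$ is a component containing~$P$, and so equals~$Z_0$.

\step{Counting paths}
Since $Z_0$ is a cone, $Z_1=Z_0\cap\{z=1\}$ is absolutely irreducible. It is defined over~$\bbF_q$, and has bounded degree by B\'ezout's inequality. Its rational points are elements $\gamma\in\cO$ with $\nr\gamma=\tau^k$ and $\gamma\equiv\xi\pmod f$.

Let $\ell$ be a letter. Neither of the linear conditions $\tau\mid\bar\ell\gamma$ and $\tau\mid\gamma\bar\ell$ holds throughout~$C_-$. Indeed, at $s=1$, the values of $\tilde u$ on $E_-$ are dense in~$\Fb^2$, the values of $\tilde v$ fill~$\Fb^2$, and $E_-$ is irreducible. So each condition defines a proper subvariety of~$Z_1$. By the Lang--Weil estimates, $Z_1$ has rational points, and each condition holds for a proportion $O(1/q)$ of them.

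In particular, only a proportion $O(1/q)$ are divisible by~$\tau$. The others give paths of length $k$ from $y$ to~$y'$, and any given first or last edge occurs in a proportion $O(1/q)$ of these. So we can greedily choose $\Omega(q)$ paths with distinct first edges and distinct last edges. As $k/2<2n$, a vertex other than $y$ and $y'$ lies in the first half of at most one of these paths, and in the second half of at most one. A second greedy choice gives $\Omega(q)$ edge-disjoint paths.
\end{proof}

\thmbox{
\begin{cor}\label{corDiam}
If $n\geqslant200$ and $q$ is sufficiently large in terms of $n$, then $X$ has diameter at most $4n+21$.
\end{cor}
}

\begin{proof}
Take $r=5$, so $h=21$. By Theorem~\ref{thmX}(a,b), every vertex is within $h+1$ steps of one whose distance from every partner of $y'$ exceeds~$h$. Now apply Theorem~\ref{thmPaths}.
\end{proof}

This bound is $\frac43\log_q|X|+O(1)$, with an absolute constant. For Ramanujan graphs, eigenvalues give the coefficient $2$ in place of~$\frac43$. Sardari \& Zargar~\cite{SZ} obtain $\frac43+\varepsilon$ for Morgenstern's graphs with $q$ fixed, assuming a conjecture on sums of Kloosterman sums. Corollary~\ref{corDiam} is unconditional, but requires $q$ to be large.

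\section{The second construction}

It remains to bring partners closer together. An edge between one pair of partners serves every pair that reaches it along short parallel walks, so few new edges are needed. They create short cycles, which we open up by passing to a cyclic cover, a standard way of increasing girth~\cite{EJ}. The vertices in a fibre of the cover are then far apart, and a second kind of new edge deals with them. Edges are always added by switching, as in~\cite{ES}, so that degrees are preserved.

We begin with the lemma that supplies the cover.

\thmbox{
\begin{lem}\label{lemVolt}
For all $K$ and $\mu$ there is an odd prime $S$ with the following property. Let $\cC$ be a family of affine forms over $\bbZ_S$ in finitely many variables. Suppose that each form involves at most $K$ variables, one of which is designated its \emph{pivot}, and that no variable is the pivot of more than $\mu$ forms.

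Then there is a random assignment of values under which no form in $\cC$ ever vanishes, and for which the following holds. If $P_1,\dots,P_T$ are nonconstant affine forms in disjoint sets of at most $K$ variables, then with probability at least $1-2\exp(-T/2S)$ there is an $i$ such that either
\begin{enumerate}[\upshape(A)]\itemsep0pt
\item $P_i$ vanishes, or
\item $P_i-\lambda C$ vanishes, for some $C\in\cC$ involving every variable of $P_i$ and some $\lambda$ that makes one of those variables cancel.
\end{enumerate}
\end{lem}
}

\begin{proof}
Any $N\geqslant1$ forms in $\cC$ involve at least $N/\mu$ variables, so one of these variables occurs in at most $K\mu$ of them. Place such a variable last, discard the forms containing it, and repeat. This orders the variables so that each is the last variable of at most $K\mu$ forms. Assign values in this order, each uniformly among the values for which those forms do not vanish. There are always at least $S-K\mu$ choices.

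When the last variable of $P_i$ is reached, exactly one value makes $P_i$ vanish. Call $i$ \emph{blocked} if that value is excluded. If $i$ is not blocked, then the value is chosen with conditional probability at least~$1/S$. So the probability that (A) always fails, while at least $T/2$ indices are not blocked, is at most $\exp(-T/2S)$.

If $i$ is blocked, then some $Q_i=P_i-\lambda C_i$ vanishes, where $C_i\in\cC$ has the same last variable as $P_i$ and $\lambda$ cancels it. Unless (B) holds, $Q_i$ involves a variable $x_i$ of $P_i$ that is absent from~$C_i$.

There are at most $(K\mu+1)^T$ ways to specify a set of at least $T/2$ indices and such a form $C_i$ for each. Fix one. The $x_i$ are distinct and each $Q_i$ involves at most $2K$ variables. So we can greedily choose $N\geqslant T/4K$ of the $Q_i$, each involving a variable absent from the earlier ones. These have independent linear parts. If they involve $J\leqslant2KN$ variables in all, then the probability that they all vanish is at most
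$$
S^{J-N}(S-K\mu)^{-J}\;\leqslant\;(2/S)^N
$$
for large~$S$. Finally, $(K\mu+1)^T(2/S)^{T/4K}\leqslant2^{-T}$ for large~$S$.
\end{proof}

From now on, $m\geqslant40$ and
$$
n=40m,\qquad r=m,\qquad h=3m+6,\qquad g=160m-4,\qquad T=\lfloor\sqrt q\rfloor .
$$
Let $S$ be given by Lemma~\ref{lemVolt}, with $K=160m$ and with $\mu$ an absolute constant that appears below. Then take $q$ sufficiently large. We use two kinds of \emph{gadget} in~$X$.
\begin{itemize}
\item A \emph{bridge} consists of distinct partners $y,y'$, together with neighbours $y_1$ of $y$ and $y_1'$ of $y'$ that are \emph{not} partners. Its \emph{ports} are $y$ and~$y'$, and its \emph{cut edges} are $yy_1$ and~$y'y_1'$.
\item A \emph{mirror} consists of a vertex $z$, distinct neighbours $z_1,z_2$ of $z$, and a \emph{colour} $c\in\{1,\dots,\frac{S-1}2\}$. Its port is~$z$, and its cut edges are $zz_1$ and~$zz_2$.
\end{itemize}
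Two gadgets \emph{clash} if a port of one is within distance $60m$ of a partner of a port of the other. They also clash if one is a bridge with ports $y,y'$ and the other has a port $z$ with $d(y,z)+d(z,y')\leqslant160m$.

A \emph{leg} is a path of length $76m$ in~$X$.

\thmbox{
\begin{lem}\label{lemSelect}
There is a set of gadgets, no two of which clash, such that:
\begin{enumerate}[\upshape(a)]\itemsep0pt
\item For any distinct partners $x,x'$ and any edge at $x$, some leg starting with that edge, and its parallel leg from $x'$, end at the two ports of a bridge, neither arriving along a cut edge of that bridge.
\item For any vertex $x$, edge at $x$ and colour $c$, some leg starting with that edge ends at the port of a mirror of colour $c$, not arriving along a cut edge of that mirror.
\item For any vertex $v$, fewer than $300$ gadgets either have a port within distance $60m$ of~$v$ or are bridges with $d(y,v)+d(v,y')\leqslant160m$.
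\item For any pair as in Theorem~\ref{thmPaths}, $T$ of the paths given there contain no cut edge.
\end{enumerate}
\end{lem}
}

\begin{proof}
A vertex is a port of at most $q^{2h+5}$ possible gadgets. By Theorem~\ref{thmX}(d), double counting and vertex-transitivity, a given vertex $v$ satisfies $d(y,v)+d(v,y')\leqslant160m$ for $O(q^{60m+3h+9})$ possible bridges. Together with Theorem~\ref{thmX}(b,d), this shows that each gadget clashes with $O(q^{60m+4h+7})$ others, which is at most~$q^{73m}$.

Select each possible gadget independently with probability $q^{-75m}$. A given set of at most $q^{74m}$ gadgets then has $300$ or more selected members with probability at most~$q^{-300m}$. Since $|X|^2\leqslant q^{240m}$, with probability $1-o(1)$ each of the following sets has fewer than $300$ selected members:
\begin{itemize}\itemsep0pt
\item the gadgets that clash with a given gadget;
\item the gadgets described in (c), for a given $v$;
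\item the gadgets with a port on one of $T+600$ paths, fixed in advance, for a given pair in~(d).
\end{itemize}
Each gadget has two cut edges, so (c) and (d) hold for every subset of the selected gadgets.

For each of the requirements in (a) and (b), there are $q^{76m-1}$ legs, with distinct ends. Fix in advance one suitable gadget for each leg, giving a set~$A$. By Chernoff's inequality, with probability $1-o(1)$ every such $A$ has at least $\frac12q^{m-1}$ selected members.

There are at most $q^{149m}$ clashing pairs with a member in~$A$, and each is selected with probability~$q^{-150m}$. So with probability $1-o(1)$, for no $A$ are $300$ disjoint such pairs selected. Take a maximal disjoint family of them. Every selected member of $A$ that clashes with a selected gadget is one of the fewer than $600$ gadgets in this family, or clashes with one of them. So there are $O(1)$ such members. Discarding all selected gadgets that clash with another therefore leaves a member of every~$A$.
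\end{proof}

Fix such a set of gadgets. Any two ports are more than $60m$ apart; for the two ports of a bridge, this follows from Theorem~\ref{thmX}(b).

Form a graph $Y$ from $X$ by replacing the cut edges $yy_1$ and $y'y_1'$ of each bridge by \emph{new} edges $yy'$ and~$y_1y_1'$. Orient the edges of $Y$ and give each a \emph{voltage} in~$\bbZ_S$, to be chosen below. The voltage of a walk is the signed sum of the voltages of its edges. The associated cover of $Y$ has vertex set $V(Y)\times\bbZ_S$, and an edge from $x$ to $x'$ of voltage $i$ lifts to the edges $(x,j)(x',j+i)$.

Finally, for each mirror, delete from the cover the lift of $zz_1$ at $(z,0)$ and the lift of $zz_2$ at $(z,c)$. Call their other ends $\tilde z_1$ and~$\tilde z_2$, and add new edges $(z,0)(z,c)$ and $\tilde z_1\tilde z_2$. The result is a $(q+1)$-regular graph~$G$. Its new edges, among which we count the lifts of the new edges of~$Y$, form a matching.

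\begin{proof}[Proof of Theorem~\ref{thmMain}]
A \emph{short cycle} is a cycle of $Y$ of length less than~$g$. A \emph{link} is a path in $X$ of length less than $g/2$ that contains no cut edge and joins the ports of two mirrors of the same colour. Treat the voltages of the edges as variables, and let $\cC$ consist of the voltages of all short cycles and all links.

\step{Lemma~\ref{lemVolt} applies}
A short cycle contains a new edge, since $X$ has girth at least $160m$. Removing its new edges leaves nontrivial paths in~$X$. None of these joins the two ends of a cut edge of a bridge, again by the girth of~$X$. So each has length at least $60m-1$, and there are at most two of them.

If there is one path, take a middle edge of it as the pivot. Given the pivot, Lemma~\ref{lemSelect}(c) leaves fewer than $300$ choices for the bridge. The two halves of the path have length less than $80m$, so each is determined by its ends.

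If there are two paths, the longer has length at most $100m$. Take a middle edge of it as the pivot. This is within $60m$ of a port belonging to each of the two new edges, so Lemma~\ref{lemSelect}(c) bounds the choices for those edges. The shorter path and the halves of the longer are again determined by their ends. The same reasoning applies to a link, with a middle edge as its pivot. So the number of forms with a given pivot is at most an absolute constant, which we take as~$\mu$.

No short cycle passes through the port of a mirror. With one new edge this would be a clash, and with two it would require a path of length at least~$120m$. Hence every lift of an edge of a short cycle is present in~$G$. Similarly, a link contains no ports other than its ends.

Choose the voltages by Lemma~\ref{lemVolt}.

\step{Girth}
Suppose $G$ has a cycle of length less than~$g$. It contains a new edge. Removing the new edges leaves nontrivial \emph{segments}, which project to paths in~$X$.

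Suppose both ends of a segment lie over cut edges at the same port. By the girth of~$X$, its projection runs along those cut edges. For a bridge this is impossible. For a mirror, one end is $\tilde z_1$ or $\tilde z_2$, and the segment would leave it along a deleted edge. So every segment runs between different ports and has length at least $60m-1$. Hence the cycle has one or two new edges.

If it has one, that edge belongs to a bridge, and the cycle projects to a short cycle of voltage~$0$, which is impossible. If it has two, there are four cases.

\emph{A bridge and a mirror.} The segments give $d(y,z)+d(z,y')\leqslant g+4=160m$, so the gadgets clash.

\emph{Two different bridges.} If the projections of the segments are disjoint, we again have a short cycle of voltage~$0$. If they share a vertex~$v$, the distances from $v$ to the four ports sum to at most $160m$. Let $y,y'$ be the ports of one bridge, and let $z$ be a port of the other that is nearest to~$v$. Then $d(y,z)+d(z,y')\leqslant160m$, a clash.

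In the other two cases, both segments run between the same two ports. Extend their projections to those ports, adding a cut edge at an end where necessary. The two resulting walks are non-backtracking and have total length less than $160m$, so they coincide.

\emph{The same bridge twice.} Segments use no lifts of the cut edges of a bridge, so the two segments have the same projection. The cycle therefore goes twice round a short cycle of~$Y$. As $S$ is odd, this short cycle has voltage~$0$, which is impossible.

\emph{Two mirrors.} Neither new edge is of the form $\tilde z_1\tilde z_2$, since the extended walks would then leave $z$ by different edges. So the new edges are $(z,0)(z,c)$ and $(z',0)(z',c')$, and the segments are two lifts of one path from $z$ to~$z'$. This path has length less than $g/2$, so it meets no third port. Since both lifts are present in~$G$, it contains no cut edge. Its voltage $i$ satisfies $\{i,i+c\}=\{0,c'\}$. As $c+c'\neq0$ in $\bbZ_S$, we get $i=0$ and $c=c'$. So the path is a link of voltage~$0$, which is impossible.

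Thus $G$ has girth at least~$g$.

\step{Diameter}
Consider distinct vertices $\tilde x=(x,j)$ and $\tilde x'=(x',j')$. In each of the first three cases below, we apply Lemma~\ref{lemVolt} to $T$ forms that are fixed before the voltages are chosen. There are at most $S^2q^{240m}$ pairs, so for large $q$ some choice of voltages gives (A) or (B) for all of them.

\emph{Case 1: $x$ is at distance more than $h$ from every partner of $x'$.}
Lemma~\ref{lemSelect}(d) gives $T$ edge-disjoint paths from $x$ to $x'$ in~$Y$. They contain no cut edges, and have length between $80m$ and $159m+4$. Let $P_i$ be the voltage of the $i$th path minus $j'-j$.

Under (A), this path lifts to a path from $\tilde x$ to $\tilde x'$ in~$G$. Under (B), the path is too long to lie in a link, so it is an arc of a short cycle. The vanishing of $P_i-\lambda C$ then says that the other arc from $x$ to $x'$ has voltage $j'-j$. That arc has length less than $80m$, and lifts to a path from $\tilde x$ to $\tilde x'$ in~$G$.

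\emph{Case 2: $x$ and $x'$ are distinct partners.}
Lemma~\ref{lemSelect}(a) gives $q+1$ walks from $x$ to~$x'$, each made of a leg, a new edge and a reversed leg. Any port on one of the legs from~$x$, other than the port at its end, is within $16m$ of~$x$. There is at most one port that close to~$x$. So at most two of these legs contain a cut edge, and the same holds at~$x'$. Discard the corresponding walks.

The legs from $x$ are edge-disjoint, as are those from~$x'$, and the new edges are distinct. So we can choose $\Omega(q)$ of the walks to be edge-disjoint. If the two legs of a walk meet, replace the walk by a path from $x$ to $x'$ in their union. At most one of the resulting paths has length less than $80m$, by the girth of~$X$. Arguing with $T$ of the others as in Case~1, we find that $\tilde x$ and $\tilde x'$ are within distance $152m+1$.

\emph{Case 3: $x=x'$.}
Interchanging the two vertices if necessary, we have $j'=j+c$ for a colour~$c$. As in Case~2, Lemma~\ref{lemSelect}(b) gives $T$ edge-disjoint legs from $x$ to ports of mirrors of colour~$c$, containing no cut edges. Let $P_i$ be $j$ plus the voltage of the $i$th leg, and let $z$ be the end of that leg.

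Under (A), the lifts of the leg from $\tilde x$ and $\tilde x'$ end at the adjacent vertices $(z,0)$ and $(z,c)$. Under (B), the leg cannot lie in a short cycle, since it contains~$z$. So it is a final part of a link from some $z'$ to~$z$. The vanishing of $P_i-\lambda C$ says that the rest of the link, followed from $x$ to~$z'$, lifts to a path from $\tilde x$ to $(z',0)$. It then also lifts to a path from $\tilde x'$ to the adjacent vertex $(z',c)$. Either way, the distance is at most $152m+1$.

\emph{Case 4: $x$ is within distance $h$ of a partner of $x'$.}
It suffices to move $\tilde x$ and $\tilde x'$ at most $h+2$ steps each in~$G$ so that they lie over partners. By Cases 2 and~3, their distance is then at most
$$
2(h+2)+152m+1\;=\;158m+17\;\leqslant\;159m+4 .
$$

Take a path of length at most $h$ in $X$ from $x$ to a partner of~$x'$. Its parallel path joins a partner of $x$ to~$x'$. Try to lift the first path to $G$ starting from~$\tilde x$, and the second starting from~$\tilde x'$. If either attempt succeeds, we are done. Otherwise each stops at a vertex where the required lift of a cut edge is missing. The ports of these two cut edges lie on parallel paths of length at most~$h$. As no two gadgets clash, they belong to the same gadget.

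Suppose it is a bridge. Let $v$ be the partner of $y_1$ adjacent to~$y'$. Then $v\neq y_1'$, so $y'v$ is not a cut edge. Every vertex over $y$ or $y'$ is therefore within two steps of a vertex over~$v$, and every vertex over $y_1$ or $y_1'$ is within one step of a vertex over~$y_1$. Any two vertices of $\{v,y_1\}$, equal or not, are partners.

Suppose it is a mirror. The lift of $zz_1$ at $(z,c)$ is present in~$G$. So each of $(z,0)$, $(z,c)$, $\tilde z_1$ and $\tilde z_2$ is within two steps of a vertex over~$z_1$, and $z_1$ is its own partner.

Thus $G$ has diameter at most $159m+4$.
\end{proof}

Among regular graphs of degree at least three, the upper limit of the ratio of girth to diameter, as the diameter grows, therefore lies between $\frac{160}{159}$ and~$2$. The argument of Erd\H{o}s \& Sachs gives the lower bound~$1$. To carry our method over to a fixed degree, the main requirement would be a version of Theorem~\ref{thmPaths} for fixed $q$ and growing~$n$, which the Lang--Weil estimates do not provide.

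\end{document}
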